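\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\bu}{\mathbf u}
\newcommand{\bt}{\mathbf t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rb}{{\rm b}}
\newcommand{\re}{{\rm e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Transition asymptotics of Hankel determinants and Selberg integrals for a Jacobi weight with merging singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Hankel determinants, and their analogues for an arbitrary Dyson index, generated by
$$w(x;\bt)=(1-x)^{\beta_+}(1+x)^{\beta_-}h(x)\prod_{j=1}^m|x-t_j|^{\alpha_j},\qquad x\in(-1,1).$$
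The exponents are real, $h$ is positive with a H\"older continuous derivative, and the $t_j$ are complex. We find the large-$n$ asymptotics, including the constant term, when any number of the $t_j$ approach the hard edges, the interval or one another, at arbitrary rates. Two universal transition functions describe all these regimes. The result contains the Painlev\'e III transition of Zeng, Xu and Zhao as a special case. For root singularities it determines the bounded factor left open by Claeys, Glesner, Minakov and Yang, and it gives the Fisher--Hartwig formula for the Jacobi ensemble at every Dyson index.
\end{abstract}

\section{Introduction and statement of results}

Consider the weight
\begin{equation}\label{weight}
w(x;\bt)=(1-x)^{\beta_+}(1+x)^{\beta_-}h(x)\prod_{j=1}^m|x-t_j|^{\alpha_j},\qquad x\in(-1,1),
\end{equation}
where $\beta_\pm>-1$, $\alpha_j\in\mathbb R$, $t_j\in\mathbb C$, and $h>0$ belongs to $C^{1+\varepsilon_0}[-1,1]$ for some $\varepsilon_0\in(0,1)$. For $\kappa>0$ put
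\begin{equation}\label{Dn}
D_n[w]=\frac1{n!}\int_{[-1,1]^n}\prod_{i=1}^n w(x_i)\prod_{i<k}|x_i-x_k|^{2\kappa}\prod_{i=1}^n dx_i .
\end{equation}
For $\kappa=1$ this is the Hankel determinant $\det\big(\int x^{i+k}w\,dx\big)_{i,k=0}^{n-1}$. In general it is the partition function of a perturbed Jacobi ensemble with Dyson index $2\kappa$. When $m=0$ and $h=1$ it is Selberg's integral \cite[Ch.\;4]{For},
\begin{equation*}
S_n=\frac{2^{n(\beta_++\beta_-+1)+\kappa n(n-1)}}{n!}\prod_{k=0}^{n-1}
\frac{\Gamma(\beta_++1+k\kappa)\Gamma(\beta_-+1+k\kappa)\Gamma(1+(k+1)\kappa)}{\Gamma(\beta_++\beta_-+2+(n+k-1)\kappa)\Gamma(1+\kappa)} .
\end{equation*}

For $\kappa=1$ and fixed singularities, the asymptotics of $D_n$ are due to Deift, Its and Krasovsky \cite{DIK}; see also \cite{CG}. Zeng, Xu and Zhao \cite{ZXZ} let one singularity approach each hard edge from outside. They took
\begin{equation}\label{ZXZweight}
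w(x;t)=(1-x^2)^\beta(t^2-x^2)^\alpha h(x),\qquad \beta>-1,\quad\alpha+\beta>-1,\quad t>1,
\end{equation}
with $h$ even and analytic. With $\varphi(t)=t+\sqrt{t^2-1}$, their Theorem 1 says that for $\kappa=1$, as $n\to\infty$ and $t\to1$,
\begin{equation}\label{ZXZ}
\ln\frac{D_n[w(\cdot;t)]}{D_n[w(\cdot;1)]}=\frac12\big(n\ln\varphi(t)\big)^2-4\int_0^{4n\ln\varphi(t)}\sigma_{\rm JM}\Big(\frac{s^2}{16}\Big)\frac{ds}s+o(1),
\end{equation}
where $\sigma_{\rm JM}$ is a particular solution of the $\sigma$-form of Painlev\'e III.

Related transitions for Toeplitz determinants with one emerging or two merging singularities are described by Painlev\'e V \cite{CIK,CK}. Forkel and Keating \cite{FK} treated two singularities merging in the bulk for the orthogonal and symplectic groups. For any number of singularities on the support, with nonnegative root exponents, uniform asymptotics are known up to a factor $e^{O(1)}$. This is due to Fahs \cite{Fahs} on the circle, and to Claeys, Glesner, Minakov and Yang \cite[Thm.\;2.2]{CGMY} on the interval. The evaluation of that factor when more than two singularities merge is stated as an open problem in \cite[Remark 2.4]{CGMY}.

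For general $\kappa$, Fisher--Hartwig formulas were conjectured by Forrester and Frankel \cite{FF}. On the circle, Assiotis and Najnudel \cite{AN} obtained uniform bounds and microscopic limits for nonnegative exponents. Very recently Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} proved the circular formula for root singularities, with a power rate. Their Theorem A covers fixed points, and also points whose distances are large compared with the particle spacing, provided the negative exponents add up to more than $-2$. For the Jacobi ensemble, even integer moments at one point are treated in \cite{SF}.

In this paper we determine $\ln D_n[w(\cdot;\bt)]$ up to $o(1)$ for every $\kappa>0$, every $m$ and all rates of merging. Several scales may be present at once, both at the edges and in the bulk.

\subsection{Statement of results}

We first define the transition functions. Each object below has a bulk version (subscript b) and an edge version (subscript e), and $\bullet$ stands for either.

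Write $[u]$ for the unit mass at $u$. A \emph{local configuration} is a finite list of points $u_j$ with $\Re u_j\ge0$, carrying real charges $\alpha_j$. We write it as $\bu=\sum_j\alpha_j[u_j]$, and put $\bu+\rho=\sum_j\alpha_j[u_j+\rho]$. It is \emph{interior} if all $\Re u_j>0$. In that case let
\begin{align*}
Q_\rb(\bu)&=-\frac1{4\kappa}\sum_{j,k}\alpha_j\alpha_k\ln|u_j+\bar u_k|,\\
Q_\re(\bu)&=Q_\rb(\bu)-\frac1{4\kappa}\sum_{j,k}\alpha_j\alpha_k\ln|u_j+u_k|+\frac1{2\kappa}\sum_j\alpha_j\ln|2u_j| .
\end{align*}
For $0<\delta<1$ consider the linear It\^o system on $\delta\le s\le1$,
\begin{equation}\label{SDE}
dX=-Y\frac{dZ}{\sqrt{\kappa s}},\qquad dY=-uY\,ds-X\frac{d\bar Z}{\sqrt{\kappa s}},\qquad X_\delta=1,\quad Y_\delta=\vartheta,
\end{equation}
and put $\xi_\delta(u)=X_1+Y_1$. At the edge, $Z$ is a standard real Brownian motion and $\vartheta=1$. In the bulk, $Z$ is a complex Brownian motion with $\E|Z_s|^2=s$, and $\vartheta$ is independent of $Z$ and uniform on the unit circle. We shall see that the ratios $|\xi_\delta(u)/\xi_\delta(u')|$, $\Re u,\Re u'>0$, have a joint limit in law as $\delta\to0$, denoted by $|\xi_\bullet(u)/\xi_\bullet(u')|$. For an interior configuration of total charge $A$, set
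\begin{equation}\label{Tdef}
T_\bullet(\bu)=Q_\bullet(\bu)+\lim_{L\to+\infty}\Big\{\ln\E\prod_j\Big|\frac{\xi_\bullet(u_j)}{\xi_\bullet(L)}\Big|^{\alpha_j}-Q_\bullet\big(\bu-A[L]\big)\Big\}.
\end{equation}
Let $\alpha^-=\max(-\alpha,0)$. A bulk configuration is \emph{admissible} if $\sum_j\alpha_j^-<1$. An edge configuration $a[0]+\sum_j\alpha_j[u_j]$ is \emph{admissible} if
\begin{equation}\label{adm}
\sum_j\alpha_j^-<a+\frac\kappa2\qquad\text{and}\qquad\sum_{j:\,u_j\notin\mathbb R}\alpha_j^-<1 .
\end{equation}
For admissible configurations set
\begin{equation}\label{Tdef2}
T_\bullet(\bu)=\lim_{\rho\downarrow0}T_\bullet(\bu+\rho).
\end{equation}
The functions $T_\rb$ and $T_\re$ depend on no parameter other than $\kappa$.

Now let $t_j=t_j(n)\to t_j^*\in\mathbb C$, with the exponents and $h$ fixed. Since $w$ is unchanged when $t_j$ is replaced by $\bar t_j$, we may assume
\begin{equation*}
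t_j=\tfrac12(z_j+z_j^{-1}),\qquad 0<|z_j|\le1,\quad\Im z_j\ge0,\quad z_j\to z_j^* .
\end{equation*}
Let $\omega_c$ run over $\pm1$ and the distinct limits $z_j^*$ on the unit circle. If $z_j^*=\omega_c$, write
\begin{equation*}
z_j=\omega_ce^{-u_j/(2n)},\qquad u_j=o(n).
\end{equation*}
Let $\bu_c$ be the sum of $\alpha_j[u_j]$ over these $j$. For $\omega_c=\pm1$ we add the term $a_\pm[0]$, where $a_\pm=\beta_\pm+1-\kappa/2$. Let $A_c$ be the total charge of $\bu_c$. On $T$ and $Q$, the subscript $c$ means e if $\omega_c=\pm1$, and b otherwise.

Our first result describes the transition.

\begin{thm}\label{thm1}
Let $\kappa>0$. The limits \eqref{Tdef} and \eqref{Tdef2} exist, are finite, and agree when both apply. If $\bt\to\bt^*$ as $n\to\infty$, at arbitrary rates, and each $\bu_c$ is admissible for all large $n$, then
\begin{equation}\label{main}
\ln\frac{D_n[w(\cdot;\bt)]}{D_n[w(\cdot;\bt^*)]}=n\sum_{j=1}^m\alpha_j\ln\Big|\frac{z_j^*}{z_j}\Big|+\sum_c\Big(T_c(\bu_c)-T_c(A_c[0])\Big)+o(1).
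\end{equation}
\end{thm}

\begin{remark}
The $u_j$ need not be bounded. Admissibility is automatic when all $\alpha_j\ge0$. It cannot be relaxed if all positions are to be allowed: when it fails, $w$ becomes non-integrable once the negative singularities concerned meet at a point of $(-1,1)$, or at the edge. Every bounded sequence $\bt(n)$ has a convergent subsequence. So for $\kappa=1$, Theorems \ref{thm1} and \ref{thm2} determine the factor $e^{O(1)}$ of \cite[Thm.\;2.2]{CGMY} in every regime, in the absence of jumps.
\end{remark}

The second result evaluates the denominator in \eqref{main}, after the factors with $t_j^*\notin[-1,1]$ are absorbed in $h$. Put $V_k=\frac1\pi\int_0^\pi\ln h(\cos\theta)\cos k\theta\,d\theta$.

\begin{thm}\label{thm2}
Let $\kappa>0$, let $t_1,\dots,t_m\in(-1,1)$ be fixed and distinct, and let $\alpha_j>-1$. Put $t_0=1$, $t_{m+1}=-1$, $\alpha_0=\beta_++\frac{1-\kappa}2$ and $\alpha_{m+1}=\beta_-+\frac{1-\kappa}2$. Then
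\begin{align*}
\ln\frac{D_n[w]}{S_n}={}&n\Big(V_0-\ln2\sum_{j=1}^m\alpha_j\Big)+\sum_{j=1}^m\Big(\frac{\alpha_j^2}{4\kappa}\ln\frac n{\sqrt{1-t_j^2}}+T_\rb(\alpha_j[0])\Big)\\
&+\frac1{2\kappa}\sum_{k\ge1}kV_k^2-\frac1{2\kappa}\sum_{j=0}^{m+1}\alpha_j\big(\ln h(t_j)-V_0\big)\\
&-\frac1{2\kappa}\sum_{\substack{0\le j<k\le m+1\\(j,k)\ne(0,m+1)}}\alpha_j\alpha_k\ln|2(t_j-t_k)|+o(1).
\end{align*}
The one-point constants are, for $\alpha>-1$ and $a>-\kappa/2$,
\begin{align}
e^{T_\rb(\alpha[0])}&=\lim_{N\to\infty}N^{-\frac{\alpha^2}{4\kappa}}\prod_{k=0}^{N-1}\frac{\Gamma(1+k\kappa)\Gamma(1+\alpha+k\kappa)}{\Gamma(1+\frac\alpha2+k\kappa)^2},\label{Tb0}\\
e^{T_\re(a[0])}&=\lim_{n\to\infty}(2n)^{\frac{a-a^2}{2\kappa}}\,4^{na}\prod_{k=1}^{2n-1}\frac{\Gamma(a+\frac{k\kappa}2)\Gamma(k\kappa)}{\Gamma(\frac{k\kappa}2)\Gamma(a+k\kappa)}.\label{Te0}
\end{align}
\end{thm}

The third result concerns the weight \eqref{ZXZweight}. It holds for every $\kappa$, does not require $t\to1$, and does not require $h$ to be even or analytic.

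\begin{thm}\label{thm3}
Let $w$ be the weight \eqref{ZXZweight}, with $h$ as in \eqref{weight}. Put $a=\beta+1-\kappa/2$ and
\begin{equation*}
\mathcal E(u)=T_\re(a[0]+\alpha[u])-T_\re((a+\alpha)[0]).
\end{equation*}
Fix $d>1$, and write $\varphi=\varphi(t)$ and $u=2n\ln\varphi$. Uniformly for $t\in(1,d]$,
\begin{align}
\ln\frac{D_n[w(\cdot;t)]}{D_n[w(\cdot;1)]}={}&\alpha u+2\mathcal E(u)-\frac{\alpha(\alpha+2a-1)}\kappa\ln\frac{1-\varphi^{-2}}{2\ln\varphi}\nonumber\\
&-\frac{\alpha^2}\kappa\ln\frac{1+\varphi^{-2}}2+\frac{2\alpha}\kappa\sum_{k\ge1}V_{2k}(1-\varphi^{-2k})+o(1).\label{unif}
\end{align}
The function $\mathcal E$ is continuous on $[0,\infty)$, and as $u\to\infty$,
\begin{equation}\label{conn}
\mathcal E(u)=-\frac{a\alpha}\kappa\ln u+\frac{\alpha-\alpha^2}{2\kappa}\ln2u+T_\re(a[0])-T_\re((a+\alpha)[0])+o(1).
\end{equation}
\end{thm}

\begin{remark}
For $\kappa=1$, comparison of \eqref{unif} with \eqref{ZXZ} gives
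\begin{equation*}
\mathcal E(u)=\frac{u^2}{16}-\frac{\alpha u}2-2\int_0^{2u}\sigma_{\rm JM}\Big(\frac{s^2}{16}\Big)\frac{ds}s .
\end{equation*}
Thus $T_\re$ extends the Painlev\'e III term of \cite{ZXZ} to any number of singularities and any $\kappa$. This identification is our only use of \cite{ZXZ}.
\end{remark}

The method also applies on the circle, and we use this to obtain \eqref{Tb0}. Let $\E^\circ$ denote expectation for $N$ angles with density proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^{2\kappa}$, and let $\chi^\circ(z)=\prod_k(1-ze^{-i\theta_k})$.

\begin{thm}\label{thm4}
Let $\omega_c$ be finitely many points of the unit circle, and let $\bu_c=\sum_j\alpha_{cj}[u_{cj}]$ be admissible bulk configurations with fixed charges and total charges $A_c$. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] the $\omega_c$ are fixed and distinct, and $u_{cj}=o(N)$;
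\item[(ii)] $N|\omega_c-\omega_{c'}|\to\infty$ for $c\ne c'$, and $u_{cj}=O(1)$.
\end{itemize}
Then
\begin{align*}
\ln\E^\circ\prod_{c,j}\big|\chi^\circ(\omega_ce^{-u_{cj}/N})\big|^{\alpha_{cj}}={}&\sum_c\Big(\frac{A_c^2}{4\kappa}\ln N+T_\rb(\bu_c)\Big)\\
&-\frac1{2\kappa}\sum_{c<c'}A_cA_{c'}\ln|\omega_c-\omega_{c'}|+o(1).
\end{align*}
\end{thm}

\begin{remark}
Case (ii) with one point $u_{cj}=0$ in each configuration gives the formula of \cite{CMNN} for approaching points, for all exponents $>-1$ and with no restriction on their sum. We do not recover the rate of \cite{CMNN}: as in \eqref{ZXZ}, our error terms are $o(1)$. We also do not treat jumps or complex exponents, and we do not derive differential equations for $T_\bullet$.
\end{remark}

The proofs use no Riemann--Hilbert problem. We cancel the charge of each microscopic cluster of singularities by an opposite charge a little further from the interval. A loop equation computes the cost of this, and the neutral clusters become independent. The plan of decoupling local parts and treating the remainder by loop equations was used for the unitary group by Bourgade and Falconet \cite{BF}. Loop equations in this setting go back to Johansson \cite{Joh}. Their use for optimal moment bounds follows Bourgade, Mody and Pain \cite{BMP}, and our displacement of the clusters is a form of the transport method, see \cite{Shc}. Diffusion limits of the Killip--Nenciu recursion \cite{KN} at a single point are known \cite{KS,VV,LV}, and $\xi_\bullet$ is modelled on the stochastic zeta functions of \cite{VV,LV}. Here we need joint limits at moving points. The polynomial inequalities in Section \ref{sec-boundary} are in the spirit of Mastroianni and Totik \cite{MT}.

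Section \ref{sec-diff} treats the diffusion limit. Section \ref{sec-loop} contains the loop equation and the differential identity derived from it. Section \ref{sec-cluster} analyses microscopic clusters, and the theorems are proved in Section \ref{sec-proofs}.

\section{The limiting diffusions}\label{sec-diff}

From now on $N=2n$, and $\E$ refers to the ensemble \eqref{Dn} with the reference weight $w_0(x)=(1-x^2)^{\kappa/2-1}$. Put
\begin{equation*}
\chi(z)=\prod_{i=1}^n(1-2x_iz+z^2).
\end{equation*}
We use the following result of Killip and Nenciu \cite[Thm.\;2 and Prop.\;B.2]{KN}. Let $\gamma_0,\gamma_1,\dots$ be independent, where $\gamma_k$ has density proportional to $(1-x^2)^{s_k-1}$ on $(-1,1)$ and $s_k=\kappa(k+1)/2$. Define
\begin{equation}\label{rec}
f_0=1,\quad g_0=z,\qquad f_{k+1}=f_k-\gamma_kg_k,\quad g_{k+1}=z(g_k-\gamma_kf_k).
\end{equation}
Then $\chi$ has the law of $f_{N-1}+g_{N-1}$, and in this section we identify the two. Each $\gamma_k$ is symmetric with variance $1/(2s_k+1)$, and $B_k=g_k/f_k$ is a finite Blaschke product. Let $\mathcal F_k=\sigma(\gamma_0,\dots,\gamma_{k-1})$.

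By \emph{separated centres} we mean a fixed number of points $\omega_c=\omega_c(n)$ on the closed upper half of the unit circle, two of which are $\pm1$, whose minimal distance $d_n$ satisfies $Nd_n\to\infty$.

\begin{prop}\label{prop-local}
Fix finitely many $u_j$ with $\Re u_j>0$. As $\delta\to0$, the vector $(\ln|\xi_\delta(u_j)/\xi_\delta(u_1)|)_j$ converges in law, both at the edge and in the bulk. For separated centres, the vectors
\begin{equation*}
\Big(\ln\big|\chi(\omega_ce^{-u_j/N})/\chi(\omega_ce^{-u_1/N})\big|\Big)_j
\end{equation*}
converge jointly in law to independent copies of these limits, of edge type for $\omega_c=\pm1$ and of bulk type otherwise.
\end{prop}

\begin{proof}
Fix a centre $\omega$ and a point $z=\omega e^{-u/N}$ with $u=u_j$, and let $k_\delta=\lfloor\delta N\rfloor$. Define $(\tilde f_k,\tilde g_k)=(f_k(\omega),g_k(\omega))$ for $k\le k_\delta$, and continue by the recursion \eqref{rec} at $z$. Put $\tilde B_k=\tilde g_k/\tilde f_k$, $\tilde\chi=\tilde f_{N-1}+\tilde g_{N-1}$ and $b_k=B_k(\omega)$. We show that $\tilde\chi$ approximates $\chi$, and then find its limit.

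\emph{Step 1: derivatives on the circle.} The numbers $\varrho_k=|B_k'(\omega)|$ satisfy
\begin{equation*}
\varrho_0=1,\qquad\varrho_{k+1}=1+\lambda_k\varrho_k,\qquad\lambda_k=\frac{1-\gamma_k^2}{|1-\gamma_kb_k|^2}.
\end{equation*}
The values of $\lambda_k$ at $\gamma_k$ and $-\gamma_k$ have product at most $1$, and $|\ln\lambda_k|\le\ln\frac{1+|\gamma_k|}{1-|\gamma_k|}$. Hence, for $0<p\le s_k/2$,
\begin{equation}\label{lam}
\E[\lambda_k^p\mid\mathcal F_k]\le\E\Big(\frac{1+\gamma_k}{1-\gamma_k}\Big)^p=\frac{\Gamma(s_k+p)\Gamma(s_k-p)}{\Gamma(s_k)^2}\le e^{C_0p^2/(k+1)},
\end{equation}
where $C_0$ depends only on $\kappa$. Fix $0<p\le\min(1,\kappa/4)$ with $C_0p\le1/2$. Then
\begin{equation}\label{lamprod}
\E\big[(\lambda_l\cdots\lambda_{k-1})^p\mid\mathcal F_l\big]\le(k/l)^{p/2},\qquad 1\le l\le k.
\end{equation}
For large $k$ and $l=\lfloor k/2\rfloor$, the nonnegative difference $\varrho_k-\varrho_l\lambda_l\cdots\lambda_{k-1}$ has mean $O(k)$, by \eqref{lam} with exponent $1$. Therefore
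$k^{-p}\E\varrho_k^p\le2^{-p/2}l^{-p}\E\varrho_l^p+C$, and so $\E\varrho_k^p\le C(k+1)^p$.

For a finite Blaschke product $B$, Julia's lemma states that
\begin{equation*}
\frac{|B(\omega)-B(z)|^2}{1-|B(z)|^2}\le|B'(\omega)|\,\frac{|\omega-z|^2}{1-|z|^2}.
\end{equation*}
Since $1-|B(z)|^2\le2|B(\omega)-B(z)|$, this gives $|B(z)-B(\omega)|\le C|B'(\omega)|/N$. Also $\tilde B_k(\omega)=b_k$ and $|\tilde B_k'(\omega)|\le\varrho_k$, because this derivative obeys the same recursion, started from $0$ at $k_\delta$. Evaluating at $z$ from now on, we obtain
\begin{equation}\label{julia}
|B_k-b_k|\le C\varrho_k/N,\qquad\E|B_k-b_k|+\E|\tilde B_k-b_k|\le C\big((k+1)/N\big)^p .
\end{equation}

\emph{Step 2: the first $k_\delta$ steps are negligible.} Choose $k_0\ge1$ with $s_{k_0}\ge3$, so that $\E[\gamma_k^2(1-|\gamma_k|)^{-2}]\le C/k$ for $k\ge k_0$. Let $U_k,U_k'$ be $\mathcal F_k$-measurable with values in the closed unit disc. Over any range of indices $k\ge k_0$,
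\begin{equation}\label{mart}
\E\Big|\sum_k\ln\Big|\frac{1-\gamma_kU_k}{1-\gamma_kU_k'}\Big|\,\Big|\le C(S+\sqrt S),\qquad S=\sum_k\frac{\E|U_k-U_k'|}k .
\end{equation}
Indeed, the conditional second moment of the $k$-th term is $O(|U_k-U_k'|/k)$. By the symmetry of $\gamma_k$, so is its conditional mean.

For $k\ge k_\delta$ we have
\begin{equation*}
B_{k+1}-\tilde B_{k+1}=\frac{z(1-\gamma_k^2)(B_k-\tilde B_k)}{(1-\gamma_kB_k)(1-\gamma_k\tilde B_k)}.
\end{equation*}
Compare both factors in the denominator with $1-\gamma_kb_k$. By \eqref{julia} and \eqref{mart},
\begin{equation*}
|B_k-\tilde B_k|\le C\,\frac{\varrho_{k_\delta}}N\lambda_{k_\delta}\cdots\lambda_{k-1}\,e^{\Sigma_k},\qquad\E|\Sigma_k|\le C,\qquad k_\delta\le k<N,
\end{equation*}
with $C$ independent of $\delta$. By \eqref{lamprod}, the factor in front of $e^{\Sigma_k}$ has $p$-th moment $O(\delta^{p/2})$. Since $|B_k-\tilde B_k|\le2$, it follows that $\sup_{k<N}\E|B_k-\tilde B_k|\to0$ as $n\to\infty$ and then $\delta\to0$. Together with \eqref{julia}, this gives $\sum_{1\le k<N}\E|B_k-\tilde B_k|/k\to0$ in the same double limit. By \eqref{mart},
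\begin{equation*}
\ln\Big|\frac{f_{N-1}}{\tilde f_{N-1}}\Big|=\sum_{k=0}^{N-2}\ln\Big|\frac{1-\gamma_kB_k}{1-\gamma_k\tilde B_k}\Big|\to0\quad\text{in probability}.
\end{equation*}
Here the finitely many terms with $k<k_0$ tend to $0$ by \eqref{julia}.

It remains to control the factor $1+B_{N-1}$ in $\chi=f_{N-1}(1+B_{N-1})$. With $\lambda_k'=(1-\gamma_k^2)/|1-\gamma_kB_k|^2$, we have
$1-|B_{k+1}|^2=1-|z|^2+|z|^2\lambda_k'(1-|B_k|^2)$. Hence
\begin{equation*}
1-|B_{N-1}|^2\ge\frac1{Cn}\sum_{k=n}^{N-1}\lambda_k'\cdots\lambda_{N-2}' .
\end{equation*}
By symmetry, $\E\ln\lambda_k'\ge\E\ln\frac{1-\gamma_k^2}{1+\gamma_k^2}\ge-C/k$. Concavity of the logarithm gives $\E\ln(1-|B_{N-1}|^2)\ge-C$, so $1/|1+B_{N-1}|$ is tight. We conclude that
\begin{equation}\label{forget}
\ln|\chi(z)/\tilde\chi(z)|\to0\quad\text{in probability, as $n\to\infty$ and then $\delta\to0$}.
\end{equation}

\emph{Step 3: the limit for fixed $\delta$.} Put
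\begin{equation*}
X_k=\frac{\tilde f_k}{f_{k_\delta}(\omega)},\qquad Y_k=\frac{\omega^{N-1-k}\tilde g_k}{f_{k_\delta}(\omega)},\qquad\zeta_k=\gamma_k\omega^{k+1-N}.
\end{equation*}
For $k\ge k_\delta$,
\begin{equation*}
X_{k+1}=X_k-\zeta_kY_k,\qquad Y_{k+1}=e^{-u/N}(Y_k-\bar\zeta_kX_k).
\end{equation*}
Moreover $X_{k_\delta}=1$, $Y_{k_\delta}=\omega^{N-1-k_\delta}b_{k_\delta}$ and $\tilde\chi=f_{k_\delta}(\omega)(X_{N-1}+Y_{N-1})$.

By Abel summation, $\sum_{k_\delta\le k<sN}\lambda^k\,\E\gamma_k^2=O(1/(\delta N|1-\lambda|))$ for $|\lambda|=1$, $\lambda\neq1$. Apply this to $\lambda=\omega_c\bar\omega_{c'}$ and $\lambda=\omega_c\omega_{c'}$. Lindeberg's theorem then shows that the processes $\sum_{k_\delta\le k<sN}\zeta_k$ for the various centres converge jointly to independent processes $\int_\delta^sdZ_r/\sqrt{\kappa r}$. These are real at $\pm1$ and complex elsewhere. The sums are martingales bounded in $L^2$ and are independent of $\mathcal F_{k_\delta}$. For a linear equation driven by such martingales, joint convergence of the noise and the initial data implies convergence of the solutions \cite[Thm.\;5.4]{KP}. So along any subsequence on which the initial data converge, $(X,Y)$ converges to a solution of the equations in \eqref{SDE}, jointly for all centres and all $u_j$.

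At $\omega=\pm1$ we have $b_k=\omega^{k+1}$, so $Y_{k_\delta}=1$. For the bulk centres, apply the convergence just proved with $u=0$ on an interval $[\delta',\delta]$, where $Y_k/X_k=\omega^{N-1-k}b_k$. In the limit $b=Y/X$ is unimodular, and It\^o's formula gives $d\arg b=2\Im(b\,dZ)/\sqrt{\kappa s}$. Thus every limit law of the bulk phases at time $\delta$ is a convolution with independent Gaussians of variance $(2/\kappa)\ln(\delta/\delta')$. Since $\delta'$ is arbitrary, these phases are asymptotically independent and uniform.

Finally, \eqref{SDE} gives
\begin{equation*}
d(|X|^2-|Y|^2)=\Big(2\Re u\,|Y|^2-\frac{|X|^2-|Y|^2}{\kappa s}\Big)ds .
\end{equation*}
So $|X_1|>|Y_1|$, and $\xi_\delta(u)\ne0$. Hence the vectors in the proposition, formed with $\tilde\chi$, converge jointly to independent vectors formed with $\xi_\delta$. By \eqref{forget}, the laws of the latter form a Cauchy family in the Prokhorov metric as $\delta\to0$, and the vectors formed with $\chi$ converge to the limit of that family.
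\end{proof}

\section{Loop equation and differential identity}\label{sec-loop}

For a finite real measure $\mu$ on the closed unit disc, put
\begin{equation*}
w_\mu(x)=w_0(x)\exp\int\ln|1-2xz+z^2|\,d\mu(z),\qquad F_n(\mu)=\frac{D_n[w_\mu]}{D_n[w_0]}=\E e^{\int\ln|\chi|d\mu}.
\end{equation*}
Let $\E_\mu$ denote expectation for the weight $w_\mu$, and $\|\cdot\|$ the associated $L^2$ norm. In this section we assume, for some $M\geq1$, that
\begin{equation}\label{class}
\int d|\mu|\le M,\qquad 1-|z|\ge\frac1{MN}\ \text{ on }\operatorname{supp}\mu .
\end{equation}
All constants in this section depend only on $M$ and $\kappa$. Define
\begin{align*}
Q(\mu)&=\frac1{2\kappa}\int\ln|1-z^2|\,d\mu(z)-\frac1{4\kappa}\iint\ln|(1-z\zeta)(1-z\bar\zeta)|\,d\mu(z)\,d\mu(\zeta),\\
Q_\mu'(z)&=\frac1{2\kappa}\ln|1-z^2|-\frac1{2\kappa}\int\ln|(1-z\zeta)(1-z\bar\zeta)|\,d\mu(\zeta),\\
H_n(\mu)&=\ln F_n(\mu)-Q(\mu),\qquad e_n(\mu)=\int\frac{d|\mu|(z)}{N(1-|z|)} .
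\end{align*}
The derivatives of $Q$ and $\ln F_n$ in the direction $[z]$ are $Q_\mu'(z)$ and $\E_\mu\ln|\chi(z)|$, respectively.

Let $\ell=\chi'/\chi$, fix $|z|<1$, and take $v(x)=2(1-x^2)/(1-2xz+z^2)$. Write $\ell$ for $\ell(z)$, and set
\begin{equation*}
J=\frac{Nz-(1+z^2)\ell}{1-z^2},\qquad
I(\zeta)=\zeta\Big[\frac{N-z\ell(z)-\zeta\ell(\zeta)}{1-z\zeta}+\frac{\ell(\zeta)-\ell(z)}{\zeta-z}\Big].
\end{equation*}
Partial fractions give the following identities, where the terms with $i=k$ in the first are read as $v'(x_i)$:
\begin{align*}
&\sum_{i,k}\frac{v(x_i)-v(x_k)}{x_i-x_k}=\ell(N-z\ell),&&\sum_iv'(x_i)=(z\ell)'-J,\\
&\sum_iv(x_i)\frac{w_0'(x_i)}{w_0(x_i)}=(2-\kappa)J,&&\sum_i\frac{-2\zeta\,v(x_i)}{1-2x_i\zeta+\zeta^2}=-I(\zeta).
\end{align*}
Let $\mu^\sharp$ be the average of $\mu$ and its image under complex conjugation. Since $vw_0$ vanishes at $\pm1$, integration by parts yields, for smooth $\Phi$, the loop equation
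\begin{equation}\label{loop}
\E_\mu\Big[\mathcal L\,\Phi+\sum_iv(x_i)\partial_{x_i}\Phi\Big]=0,\qquad
\mathcal L=\kappa\ell(N-z\ell)+(1-\kappa)(z\ell)'+J-\int I\,d\mu^\sharp .
\end{equation}

\begin{lem}\label{lem-law}
Under \eqref{class}, $\|\ell(z)\|\le C/(1-|z|)$ for all $n$ and all $|z|<1$.
\end{lem}

\begin{proof}
Write $\eta=1-|z|$, and set
\begin{equation*}
\Lambda=\sup_{|z|<1}\eta\|\ell(z)\|\le N,\qquad\Lambda_1=\sup_{\zeta\in\operatorname{supp}\mu^\sharp}\|\ell(\zeta)\|/N,\qquad\Pi=\ell(N-z\ell).
\end{equation*}
Cauchy's formula gives $\|\ell'(z)\|\le4\Lambda/\eta^2$. We use this for the divided difference in $I(\zeta)$ when $|\zeta-z|<\eta/2$, and the triangle inequality otherwise. The result is
\begin{equation*}
\|\mathcal L-\kappa\Pi\|\le C\frac N\eta\Big(1+\Lambda_1+\frac\Lambda{N\eta}\Big).
\end{equation*}
Let $x_k=\cos\theta_k$ and $d_{k,\pm}=|e^{\pm i\theta_k}-z|$. The function $f=n-z\ell$ satisfies
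\begin{equation*}
\Re f=\frac12\sum_{k,\pm}\frac{1-|z|^2}{d_{k,\pm}^2}>0 .
\end{equation*}
As $N-z\ell=n+f$, it follows that $|\Pi|\ge n|\ell|$ and $|\Pi|\ge|z||\ell|^2$. Both $2\sin\theta_k$ and $|1-z^2|$ are at most $d_{k,+}+d_{k,-}$. Therefore
\begin{equation*}
\sum_k|v(x_k)\partial_{x_k}\ell|=\sum_k\frac{4\sin^2\theta_k\,|1-z^2|}{d_{k,+}^3d_{k,-}^3}\le4\sum_{k,\pm}d_{k,\pm}^{-3}\le\frac{8\Re f}{\eta^2}.
\end{equation*}
Take $\Phi=\bar\Pi$ in \eqref{loop}. Since $\partial_{x_k}\Pi=2f\partial_{x_k}\ell$, we get
$\kappa\|\Pi\|^2\le\|\Pi\|\,\|\mathcal L-\kappa\Pi\|+16\|f\|^2/\eta^2$. Hence
\begin{equation}\label{Pi}
\|\Pi(z)\|\le C\frac N\eta\Big(1+\Lambda_1+\frac\Lambda{N\eta}\Big).
\end{equation}

By \eqref{class}, $\Lambda_1\le M\Lambda$. So \eqref{Pi} gives $\|\Pi(\zeta)\|\le CN^2(1+\Lambda)$ on $\operatorname{supp}\mu^\sharp$. If $|\zeta|\ge1/2$ then $\|\ell(\zeta)\|^2\le2\|\Pi(\zeta)\|$, and otherwise $|\ell(\zeta)|\le2N$. Thus $\Lambda_1\le C\sqrt{1+\Lambda}$. Inserting this in \eqref{Pi} and using $|\Pi|\ge n|\ell|$, we find
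\begin{equation}\label{boot}
\eta\|\ell(z)\|\le C_1\Big(\sqrt{1+\Lambda}+\frac\Lambda{N\eta}\Big).
\end{equation}

Put $C_2=8C_1$. We may assume $N\ge2C_2$, because $\Lambda\le N$. If $\eta<C_2/N$, let $z'$ be the point on the same radius with $\eta'=1-|z'|=C_2/N$. The Schwarz--Pick bound $|f'|\le2\Re f/(1-|z|^2)$ gives $\eta|f(z)|\le2\eta'|f(z')|$, and hence $\eta|\ell(z)|\le3C_2+4\eta'|\ell(z')|$. Using \eqref{boot} only where $N\eta\ge C_2$, we obtain
$\Lambda\le3C_2+4C_1\sqrt{1+\Lambda}+\Lambda/2$. This bounds $\Lambda$.
\end{proof}

In particular, as a point charge of $\mu$ moves,
\begin{equation}\label{move}
\text{the gradients of $\ln F_n$ and $Q$ in its position $z$ are }O\big(1/(1-|z|)\big).
\end{equation}

\begin{lem}\label{lem-diff}
Let $\tau(\zeta)=\partial_\phi\E_\mu\ln|\chi(e^{i\phi}\zeta)|\big|_{\phi=0}$ and $\psi(z,\zeta)=\arg(1-z\zeta)-\arg(1-z\bar\zeta)$. Under \eqref{class}, $|\tau(\zeta)|\le C/(1-|\zeta|)$, and
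\begin{equation}\label{diffid}
\E_\mu\ln|\chi(z)|=Q_\mu'(z)+\frac1{\kappa N}\int\psi(z,\zeta)\tau(\zeta)\,d\mu(\zeta)+O\Big(\frac1{N(1-|z|)}\Big).
\end{equation}
Consequently $|H_n(\mu)|\le Ce_n(\mu)$.
\end{lem}

\begin{proof}
Put $\fm=\E_\mu\ell$. Then $\tau(\zeta)=-\Im(\zeta\fm(\zeta))$, and Lemma \ref{lem-law} gives the first bound. We claim that
\begin{equation}\label{divdiff}
\frac{\fm(\zeta)-\fm(s)}{\zeta-s}=\frac{\bar\zeta\,\fm(\zeta)}{1-s\bar\zeta}+O\big((1-|s|)^{-2}\big).
\end{equation}
If $|\zeta-s|<(1-|s|)/2$, each of the two fractions has the size of the error. Otherwise use $(1-|\zeta|^2)|\fm(\zeta)|\le C$ and
\begin{equation*}
\frac1{\zeta-s}-\frac{\bar\zeta}{1-s\bar\zeta}=\frac{1-|\zeta|^2}{(\zeta-s)(1-s\bar\zeta)}.
\end{equation*}
Now \eqref{loop} with $\Phi=1$, Lemma \ref{lem-law} and \eqref{divdiff} give
\begin{align*}
\kappa\fm(s)={}&-\frac s{1-s^2}+\int\frac{\zeta\,d\mu^\sharp}{1-s\zeta}+\frac1N\int\zeta\fm(\zeta)\Big[\frac{\bar\zeta}{1-s\bar\zeta}-\frac\zeta{1-s\zeta}\Big]d\mu^\sharp\\
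&+O\big(N^{-1}(1-|s|)^{-2}\big).
\end{align*}
The bracket is odd under $\zeta\mapsto\bar\zeta$, and $\fm(\bar\zeta)=\overline{\fm(\zeta)}$. So in the last integral $\zeta\fm(\zeta)\,d\mu^\sharp$ may be replaced by $-i\tau(\zeta)\,d\mu$. Integrating along the radius from $0$ to $z$ and taking real parts proves \eqref{diffid}.

Since $|\psi|\le\pi$, formula \eqref{diffid} gives $\frac d{ds}H_n(s\mu)=O(e_n(\mu))$ for $0\le s\le1$. This proves the last assertion.
\end{proof}

\section{Analysis of microscopic clusters}\label{sec-cluster}

A sequence of measures, indexed by $n$ or by a subsequence, is called \emph{clustered} if
\begin{equation*}
\mu=\sum_c\mu_c+\nu,\qquad\mu_c=\sum_j\alpha_{cj}\big[\omega_ce^{-u_{cj}/N}\big],
\end{equation*}
and the following conditions hold.
\begin{itemize}
\item The $\omega_c$ are separated centres.
\item The charges $\alpha_{cj}$ are fixed and the $u_{cj}$ converge. The limiting local configuration is denoted by $\bu_c^\infty$. It may be empty.
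\item The measure $\nu$ has bounded total variation and is supported in $|z|\le1-1/N$, and $e_n(\nu)\to0$.
\end{itemize}

\subsection{Singularities off the interval}

\begin{prop}\label{prop-int}
The limit \eqref{Tdef} exists for every interior configuration. If $\mu$ is clustered and all $\bu_c^\infty$ are interior, then
\begin{equation*}
H_n(\mu)\to\sum_c\big(T_c(\bu_c^\infty)-Q_c(\bu_c^\infty)\big).
\end{equation*}
\end{prop}

\begin{proof}
By \eqref{move} we may replace the $u_{cj}$ by their limits. Fix $L\ge1$, let $A_c$ be the total charge of $\mu_c$, and put
\begin{equation*}
\nu'=-\sum_cA_c\big[\omega_ce^{-L/N}\big],\qquad\varsigma_c=-\frac1{\kappa N}\int\psi(z,\omega_c)\,d(\nu'-\nu)(z).
\end{equation*}
Then $\varsigma_c=O(1/N)$, and $\varsigma_c=0$ for $\omega_c=\pm1$. Let $\mu_{c,s}$ be $\mu_c$ rotated through the angle $s\varsigma_c$, and consider the path
\begin{equation*}
\mu(s)=\sum_c\mu_{c,s}+\nu+s(\nu'-\nu),\qquad0\le s\le1 .
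\end{equation*}
For large $n$ it satisfies \eqref{class} with $M$ independent of $L$. With $\tau$ formed from $\mu(s)$,
\begin{equation}\label{path}
\frac d{ds}\ln F_n(\mu(s))=\int\E_{\mu(s)}\ln|\chi|\,d(\nu'-\nu)+\sum_c\varsigma_c\int\tau\,d\mu_{c,s}.
\end{equation}

Insert \eqref{diffid}, and write $\epsilon=e_n(\nu)+e_n(\nu')$. In the term containing $\psi$, the part of $\mu(s)$ coming from $\nu$ and $\nu'$ contributes $O(\epsilon)$. On the support of $\mu_{c,s}$ we have $\tau=O(N)$ and
\begin{equation*}
\psi(z,\zeta)=\psi(z,\omega_c)+O\big(N^{-1}(1-|z|)^{-1}\big).
\end{equation*}
So $\mu_{c,s}$ contributes $-\varsigma_c\int\tau\,d\mu_{c,s}+O(\epsilon)$, and this cancels the last sum in \eqref{path}. Hence
\begin{equation*}
\frac d{ds}\ln F_n(\mu(s))=\int Q'_{\mu(s)}\,d(\nu'-\nu)+O(\epsilon).
\end{equation*}
The integral on the right differs from $\frac d{ds}Q(\mu(s))$ only by the effect of the rotations. These preserve $|1-z\bar\zeta|$ within a cluster. Every other logarithm in $Q$ that involves a rotating point has angular derivative $O(1/d_n)$, or $O(1/(1-|\zeta|))$ if its second point $\zeta$ comes from $\nu$ or $\nu'$. Therefore
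\begin{equation*}
H_n(\mu(1))-H_n(\mu)=O\big(\epsilon+1/(Nd_n)\big).
\end{equation*}
Next rotate the charges of $\nu'$ through the same angles $\varsigma_c$. By \eqref{move} this costs $O(1/L)$. We arrive at a measure $\mu'$ consisting of the neutral configurations $\bu_c^\infty-A_c[L]$ at the separated centres $\omega_ce^{i\varsigma_c}$, and
\begin{equation}\label{screen}
\limsup_{n\to\infty}|H_n(\mu)-H_n(\mu')|\le C/L .
\end{equation}

Each logarithm in $Q(\mu')$ either equals its value at the centres up to $o(1)$, or equals the corresponding logarithm in $Q_c$ minus $\ln N$, up to $o(1)$. By neutrality, the values at the centres and the terms $\ln N$ cancel. Thus $Q(\mu')\to\sum_cQ_c(\bu_c^\infty-A_c[L])$. In the same way $Q(2\mu')$ is bounded, so $F_n(2\mu')$ is bounded by Lemma \ref{lem-diff}. The variables $\exp\int\ln|\chi|\,d\mu'$ are therefore uniformly integrable. Proposition \ref{prop-local} now gives
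\begin{equation*}
H_n(\mu')\to\sum_c\Theta_{c,L},
\end{equation*}
where $\Theta_{c,L}$ is the expression in braces in \eqref{Tdef} for $\bu_c^\infty$.

For a single cluster, \eqref{screen} shows that $|\Theta_{c,L}-\Theta_{c,L'}|\le C/L+C/L'$. So the limit \eqref{Tdef} exists. Letting $L\to\infty$ in \eqref{screen} completes the proof.
\end{proof}

\subsection{Singularities reaching the interval}\label{sec-boundary}

We use a comparison principle. Suppose that two weights satisfy
\begin{equation}\label{comp}
\int_{-1}^1|P|^{2\kappa}w\,dx\le\int_{-1}^1|P|^{2\kappa}\tilde w\,dx\quad\text{for all polynomials $P$ of degree less than $n$}.
\end{equation}
Then $D_n[w]\le D_n[\tilde w]$. Indeed, as a function of any one variable the product of differences in \eqref{Dn} has the form $|P|^{2\kappa}$. So $w$ can be replaced by $\tilde w$ in one variable at a time.

For a clustered sequence and $0\le\rho\le1$, let $\mu^\rho$ be obtained by replacing every $u_{cj}$ by $u_{cj}+\rho$. This includes the point $0$ of an edge configuration.

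\begin{lem}\label{lem-bd}
If $\mu$ is clustered and its local configurations are admissible for each $n$, then
\begin{equation*}
\lim_{\rho\downarrow0}\limsup_{n\to\infty}|\ln F_n(\mu^\rho)-\ln F_n(\mu)|=0 .
\end{equation*}
\end{lem}

\begin{proof}
Let $z_{cj}^\rho$ be the cluster points of $\mu^\rho$, and put $w^\rho=w_{\mu^\rho}\prod|z_{cj}^\rho|^{-\alpha_{cj}}$. The contribution of the constant factor to $\ln D_n$ varies by $O(\rho)$, so it suffices to compare $D_n[w^\rho]$ with $D_n[w^0]$. Write $\omega_c=e^{i\phi_c}$ and $x=\cos\theta$, with $\phi_c,\theta\in[0,\pi]$. Define
\begin{align*}
&W^\rho(\theta)=w^\rho(\cos\theta)\sin\theta,\qquad\widehat W(\theta)=W^1(\theta)\Big(1+\frac1{N\sin\theta}\Big)^{\kappa-1},\\
&K=\sum_c\ln\Big|\frac{x-\cos(\phi_c+2i/N)}{x-\cos(\phi_c+i/N)}\Big|\asymp\sum_c\big(1+N|\theta-\phi_c|\big)^{-2}.
\end{align*}
The last estimate follows from
\begin{equation}\label{cosh}
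\frac{|1-2xz+z^2|^2}{|z|^2}=\prod_\pm\big(2\cosh\ln|z|-2\cos(\theta\pm\arg z)\big).
\end{equation}
For $0<\epsilon\le1$, let $U_\epsilon$ be the set of $\theta$ within $\epsilon/N$ of $0$, $\pi$ or one of the $|\arg z_{cj}^0|$. Its measure is $O(\epsilon/N)$, and $K\asymp1$ on $U_1$. All estimates below are uniform in $\rho\in[0,1]$ and in large $n$.

\emph{Step 1: estimates for the weights.} Differentiating \eqref{cosh} in $|z|$ gives
\begin{equation}\label{off}
|\partial_\rho\ln W^\rho|\le C_\epsilon K,\qquad C_\epsilon^{-1}\le W^\rho/\widehat W\le C_\epsilon\qquad\text{outside }U_\epsilon .
\end{equation}
We claim also that
\begin{equation}\label{UI}
N\int_{U_\epsilon}W^\rho/\widehat W\,d\theta\to0\qquad\text{as }\epsilon\to0 .
\end{equation}
It suffices to prove that $W^\rho/\widehat W$ is uniformly integrable on bounded intervals of the variable $s=N(\theta-\phi_c)$. We drop the index $c$. At a bulk centre the ratio is at most $C\prod_j|s+\Im u_j|^{-\alpha_j^-}$. By H\"older's inequality and admissibility, this is bounded in $L^q$ for some $q>1$.

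At an edge, say $+1$, with configuration $a[0]+\sum_j\alpha_j[u_j]$, the ratio is at most
\begin{equation*}
Cs^{\kappa-1}(s+\rho)^{2a}\prod_j\big|s^2+(u_j+\rho)^2\big|^{-\alpha_j^-},
\end{equation*}
and
\begin{equation*}
\big|s^2+(u_j+\rho)^2\big|\ge\tfrac12(s+\rho)\big(\big|s-|\Im u_j|\big|+\rho\big).
\end{equation*}
Away from $s=0$ we again get an $L^q$ bound, from the second condition in \eqref{adm}. Put $b=2a+\kappa-2\sum_j\alpha_j^-$, which is positive by the first condition. The integral over $(r,2r)$ is $O((r/\rho)^\kappa\rho^b)$ if $r\le\rho$. If $r>\rho$ it is $O(r^b)$, by H\"older's inequality applied to the factors with non-real $u_j$. In both cases it is $O(r^{\min(\kappa,b)})$. Summing over dyadic intervals proves \eqref{UI}.

\emph{Step 2: a polynomial inequality.} The function $\Omega=K\widehat W$ satisfies
\begin{equation*}
\Omega(\theta)\le C(1+N|\theta-\theta'|)^{C}\,\Omega(\theta'),
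\end{equation*}
because $\mu^1$ has bounded total variation and lies at distance at least $1/(2N)$ from the circle. Nikolskii's inequality states that $\sup|G|^{2\kappa}\le C_\kappa r\int_{-\pi}^\pi|G|^{2\kappa}$ for a trigonometric polynomial $G$ of degree at most $r$, $r\ge1$. Let $S(\theta)=P(\cos\theta)$ with $\deg P<n$. Apply the inequality to the product of $S$ with a fixed high power of the Dirichlet kernel of degree $n$, centred at an arbitrary point and normalized to equal $1$ there. This gives
\begin{equation}\label{nik}
\sup_{[0,\pi]}|S|^{2\kappa}\Omega\le CN\mathcal I,\qquad\mathcal I=\int_0^\pi|S|^{2\kappa}\Omega\,d\theta .
\end{equation}
In particular, for a fixed small $\epsilon$ the set $U_\epsilon$ carries at most half of $\mathcal I$. By \eqref{off}, $\mathcal I\le C\int|S|^{2\kappa}KW^{\rho'}d\theta$ for all $\rho'\in[0,1]$.

Now let $\epsilon$ be arbitrary. Use \eqref{off} outside $U_\epsilon$, and \eqref{UI} with \eqref{nik} inside. We obtain
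\begin{equation*}
\int_0^\pi|S|^{2\kappa}|W^\rho-W^{\rho'}|\,d\theta\le\big(C_\epsilon|\rho-\rho'|+o_{\epsilon\to0}(1)\big)\,\mathcal I .
\end{equation*}
Hence there is a bounded function $\varpi$, with $\varpi(r)\to0$ as $r\to0$, such that
\begin{equation}\label{key}
\int_{-1}^1|P|^{2\kappa}|w^\rho-w^{\rho'}|\,dx\le\varpi(|\rho-\rho'|)\int_{-1}^1|P|^{2\kappa}Kw^{\rho'}dx .
\end{equation}

\emph{Step 3: convexity.} The function $\Psi_\rho(\lambda)=\ln D_n[w^\rho e^{\lambda K}]-\ln D_n[w^1]$ is convex and increasing on $\mathbb R$. Since $0\le K\le C$ and $1+y\le e^y$, the bound \eqref{key} and the comparison principle \eqref{comp} give
\begin{equation}\label{Psi}
\Psi_\rho(\lambda)\le\Psi_{\rho'}\big(\lambda+C_\lambda\varpi(|\rho-\rho'|)\big).
\end{equation}
Up to a bounded constant, $\sum_iK(x_i)$ equals $\sum_c\ln|\chi(\omega_ce^{-2/N})/\chi(\omega_ce^{-1/N})|$. The weight $w^1e^{\lambda K}$ is a constant multiple of one satisfying \eqref{class}. So Lemma \ref{lem-law} shows that $\Psi_1'$, and hence $\Psi_1$, is bounded on bounded intervals.

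By \eqref{Psi} with $\rho'=1$, the functions $\Psi_\rho$ are uniformly bounded above on bounded intervals. With the roles reversed, $\Psi_\rho(C)\ge\Psi_1(0)=0$ for a fixed $C$. Being convex, the $\Psi_\rho$ are therefore uniformly Lipschitz on bounded intervals. Applying \eqref{Psi} at $\lambda=0$ in both directions gives $|\Psi_\rho(0)-\Psi_0(0)|\le C\varpi(\rho)$.
\end{proof}

\begin{prop}\label{prop-cl}
The limit \eqref{Tdef2} exists and is finite for every admissible configuration, and it agrees with \eqref{Tdef} when both apply. Put
\begin{equation*}
R_\bullet(\bu)=T_\bullet(\bu)-Q_\bullet(\bu+1).
\end{equation*}
Under the hypotheses of Lemma \ref{lem-bd},
\begin{equation}\label{cl}
\ln F_n(\mu)-Q(\mu^1)\to\sum_cR_c(\bu_c^\infty).
\end{equation}
\end{prop}

\begin{proof}
A limit of admissible configurations with fixed charges is admissible. For fixed $\rho>0$,
\begin{equation*}
Q(\mu^\rho)-Q(\mu^1)\to\sum_c\big(Q_c(\bu_c^\infty+\rho)-Q_c(\bu_c^\infty+1)\big),
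\end{equation*}
since all logarithms other than those appearing in the $Q_c$ contribute $O(e_n(\nu)+1/(Nd_n))$ to the difference. By Proposition \ref{prop-int},
\begin{equation*}
\ln F_n(\mu^\rho)-Q(\mu^1)\to\sum_c\big(T_c(\bu_c^\infty+\rho)-Q_c(\bu_c^\infty+1)\big).
\end{equation*}
For interior configurations this also holds with $\rho=0$. Lemma \ref{lem-bd} for a single cluster now shows that $T_\bullet(\bu+\rho)$ is Cauchy as $\rho\downarrow0$, and that the two definitions agree. For several clusters it gives \eqref{cl}.
\end{proof}

\subsection{Unbounded local configurations}

Consider a sequence of local configurations $\bu=\bu(n)$ of one type, with fixed charges. We say that it \emph{splits} if, after discarding the points with $\Re u_j\to\infty$, the rest fall into groups with the following property. There are real $\sigma_l=\sigma_l(n)$, with $|\sigma_l-\sigma_{l'}|\to\infty$ for $l\ne l'$, such that the $l$-th group translated by $-i\sigma_l$ converges to a configuration $\mathbf v_l$.

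In the edge case we require that no two $\sigma_l$ have opposite signs, and that the group containing $a[0]$ has $\sigma_l=0$. That group is of edge type, and all other groups are of bulk type. If $\bu$ is admissible, so is each group, since the points in a bulk group of an edge configuration are eventually non-real.

\begin{lem}\label{lem-split}
If a sequence of admissible configurations $\bu$ splits, then $R_\bullet(\bu)\to\sum_lR(\mathbf v_l)$, where each term on the right is taken with the type of its group.
\end{lem}

\begin{proof}
In the bulk case let $\omega=i$. In the edge case let $\omega=1$ if the $\sigma_l$ are nonpositive, and $\omega=-1$ otherwise. For an even integer $N'$ put $\mu'=\sum_j\alpha_j[\omega e^{-u_j/N'}]$, where the sum includes all the charges of $\bu$.

For each fixed $n$, apply Proposition \ref{prop-cl} to the single cluster $\bu(n)$. It allows us to choose an increasing sequence $N'=N'(n)\ge n(1+\max_j|u_j|)$ such that
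\begin{equation*}
\big|\ln F_{N'/2}(\mu')-Q(\hat\mu')-R_\bullet(\bu(n))\big|<1/n ,
\end{equation*}
where $\hat\mu'$ is $\mu'$ with all its points multiplied by $e^{-1/N'}$.

As $n\to\infty$, the measures $\mu'$ form a clustered sequence. Its clusters have centres $\omega e^{-i\sigma_l/N'}$ and limits $\mathbf v_l$, and the discarded points make up $\nu$. Multiplying the discarded points by $e^{-1/N'}$ changes $Q$ by $o(1)$. A second application of Proposition \ref{prop-cl} proves the lemma.
\end{proof}

\section{Proof of the theorems}\label{sec-proofs}

We first represent $h$ by a measure. Let $P(\cos\theta)=P_0+2\sum_{k=1}^rP_k\cos k\theta$. On the circle $z=e^{-1/r+i\phi}$ define
\begin{equation*}
d\nu_P=-\frac1\pi\sum_{k=1}^rkP_ke^{k/r}\cos k\phi\,d\phi .
\end{equation*}
Then $\int z^kd\nu_P=-kP_k$, so $\int\ln|1-2xz+z^2|\,d\nu_P=P(x)-P_0$. By Parseval's identity, the total variation of $\nu_P$ is at most $Cr\sup|P|$.

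By Jackson's theorem, $\ln h=\sum_{l\ge0}P^{(l)}$ with $\deg P^{(l)}\le2^l$ and $\sup|P^{(l)}|\le C2^{-l(1+\varepsilon_0)}$. Let $\nu_h$ be the sum of the measures $\nu_{P^{(l)}}$, taken with $r=2^l$, over $2^l\le n$. It has bounded total variation, it is supported in $|z|\le1-1/N$, and $e_n(\nu_h)=O(n^{-\varepsilon_0})$. The omitted terms change $\ln D_n$ by $O(n^{-\varepsilon_0})$.

Put
\begin{equation*}
\mu_0=a_+[1]+a_-[-1]+\sum_{j=1}^m\alpha_j[z_j],\qquad\mu=\mu_0+\nu_h .
\end{equation*}
Since $|x-t_j|=|1-2xz_j+z_j^2|/|2z_j|$,
\begin{equation}\label{DF}
\ln\frac{D_n[w]}{D_n[w_0]}=n\Big(V_0-(a_++a_-)\ln2-\sum_j\alpha_j\ln|2z_j|\Big)+\ln F_n(\mu)+o(1).
\end{equation}
Let $\hat\mu_0$ be $\mu_0$ with all its points multiplied by $e^{-1/N}$. The series $\sum_lP^{(l)}(\cos\theta)$ converges in the Sobolev space $H^1$. Expanding the logarithms in $Q$ therefore gives, uniformly in $\bt$,
\begin{equation}\label{Qh}
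Q(\hat\mu_0+\nu_h)=Q(\hat\mu_0)+\frac1\kappa\sum_{k\ge1}\Big(\frac k2V_k^2+V_{2k}-V_k\Re\int z^kd\mu_0\Big)+o(1).
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}\label{sec-pf1}

The assertions about \eqref{Tdef} and \eqref{Tdef2} are in Propositions \ref{prop-int} and \ref{prop-cl}. With $\omega_c$ and $\bu_c$ as in the theorem, we claim that
\begin{equation}\label{master}
\ln F_n(\mu)=Q(\hat\mu_0+\nu_h)-\sum_cQ_c(\bu_c+1)+\sum_cT_c(\bu_c)+o(1).
\end{equation}
Every subsequence has a further subsequence along which all the $\bu_c$ split. The sign condition at the edges holds because $\Im z_j\ge0$. Along this subsequence $\mu$ is clustered. Its clusters are the groups of the $\bu_c$, with centres $\omega_ce^{-i\sigma_l/N}$. The measure $\nu$ consists of $\nu_h$ and the point charges with $N(1-|z_j|)\to\infty$, and multiplying these points by $e^{-1/N}$ changes $Q$ by $o(1)$.

By Proposition \ref{prop-cl}, $\ln F_n(\mu)-Q(\hat\mu_0+\nu_h)$ converges to the sum of $R(\mathbf v_l)$ over all groups. By Lemma \ref{lem-split}, $\sum_cR_c(\bu_c)$ has the same limit. This proves \eqref{master}.

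If $z_j$ and $z_k$ tend to the same $\omega_c$, then $u_j,u_k=o(N)$, and so
\begin{equation*}
\ln|1-z_j\bar z_ke^{-2/N}|-\ln|u_j+\bar u_k+2|=-\ln N+o(1).
\end{equation*}
At an edge the same holds without the conjugation, and for the points $\pm1$ themselves. All remaining logarithms in $Q(\hat\mu_0)$ converge to their values at $\bt^*$, and so does the series in \eqref{Qh}. Thus $Q(\hat\mu_0+\nu_h)-\sum_cQ_c(\bu_c+1)$ changes by $o(1)$ when $\bt$ is replaced by $\bt^*$. Writing \eqref{DF} and \eqref{master} for $\bt$ and for $\bt^*$, and subtracting, we obtain \eqref{main}. \qed

\subsection{Proof of Theorem \ref{thm4}}

We follow Sections \ref{sec-diff}--\ref{sec-cluster} with $\chi^\circ$ in place of $\chi$ and $N/2$ in place of $n$. All centres are now of bulk type and may lie anywhere on the circle. The ensemble entered the argument in three places, and we give the replacement for each.

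\emph{The recursion.} By \cite[Thm.\;1 and Prop.\;B.2]{KN}, $\chi^\circ$ has the law of $f_{N-1}+g_{N-1}$, where
\begin{equation*}
f_0=1,\quad g_0=\vartheta z,\qquad f_{k+1}=f_k-\gamma_kg_k,\quad g_{k+1}=z(g_k-\bar\gamma_kf_k).
\end{equation*}
Here $\vartheta$ is uniform on the circle, $\gamma_k$ has density proportional to $(1-|\gamma|^2)^{2s_k-1}$ on the disc, and all these variables are independent. We have used the rotation invariance of the $\gamma_k$ to move the final phase of \cite{KN} to $g_0$. Each $\gamma_k$ is symmetric, with $\E|\gamma_k|^2=1/(2s_k+1)$ and $\E\gamma_k^2=0$. Now $\lambda_k=(1-|\gamma_k|^2)/|1-\gamma_kb_k|^2$ is a Poisson kernel, so $\E[\lambda_k^p\mid\mathcal F_k]\le1$ for $0<p\le1$. This replaces \eqref{lam}. The proof of Proposition \ref{prop-local} then applies with $|\gamma_k|^2$ in place of $\gamma_k^2$.

\emph{The loop equation.} Integrating by parts in the angles with $v(\theta)=i/(z-e^{i\theta})$ gives \eqref{loop} with
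\begin{equation*}
\mathcal L=\kappa\ell(N-z\ell)+(1-\kappa)(z\ell)'-\frac12\int\Big[\bar\zeta\,\frac{N-z\ell(z)-\overline{\zeta\ell(\zeta)}}{1-z\bar\zeta}+\zeta\,\frac{\ell(\zeta)-\ell(z)}{\zeta-z}\Big]d\mu .
\end{equation*}
The function $f=N/2-z\ell$ again has positive real part, and
\begin{equation*}
\sum_k|v(\theta_k)\partial_{\theta_k}\ell|=\sum_k|z-e^{i\theta_k}|^{-3}\le2\Re f/\eta^2 .
\end{equation*}
These are the facts used in Lemma \ref{lem-law}, which therefore holds. By \eqref{divdiff},
\begin{equation*}
\kappa\fm(s)=\int\Big(\frac12-\frac{i\tau(\zeta)}N\Big)\frac{\bar\zeta}{1-s\bar\zeta}\,d\mu+O\big(N^{-1}(1-|s|)^{-2}\big).
\end{equation*}
This gives Lemma \ref{lem-diff} with
\begin{equation*}
Q(\mu)=-\frac1{4\kappa}\iint\ln|1-z\bar\zeta|\,d\mu(z)\,d\mu(\zeta),\qquad\psi(z,\zeta)=-\arg(1-z\bar\zeta).
\end{equation*}
Proposition \ref{prop-int} follows, with the same function $T_\rb$.

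\emph{The comparison principle.} It holds with $S(\theta)=P(e^{i\theta})$ and $\deg P<N$. In Lemma \ref{lem-bd}, a cluster point $z$ of charge $\alpha$ now contributes the factor $(|e^{i\theta}-z|/\sqrt{|z|})^\alpha$ to $W^\rho$. This amounts to keeping one of the two factors in \eqref{cosh}, and we do the same in $K$. We take $\widehat W=W^1$, and the edge estimates are not needed. Proposition \ref{prop-cl} follows.

The subsequence argument of Section \ref{sec-pf1} now gives \eqref{master} in both cases (i) and (ii), with $\mu=\mu_0=\sum\alpha_{cj}[\omega_ce^{-u_{cj}/N}]$ and the circular $Q$. In both cases
\begin{equation*}
Q(\hat\mu_0)-\sum_cQ_\rb(\bu_c+1)=\sum_c\frac{A_c^2}{4\kappa}\ln N-\frac1{2\kappa}\sum_{c<c'}A_cA_{c'}\ln|\omega_c-\omega_{c'}|+o(1),
\end{equation*}
which proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm2}}

By the Morris integral \cite[Ch.\;4]{For}, the product in \eqref{Tb0} equals $\E^\circ|\chi^\circ(1)|^\alpha$. So \eqref{Tb0} is the one-point case of Theorem \ref{thm4}.

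By \eqref{rec}, $\chi(1)=2\prod_{k=0}^{N-2}(1-\gamma_k)$, and
\begin{equation*}
\E(1-\gamma_k)^a=2^a\,\frac{\Gamma(s_k+a)\Gamma(2s_k)}{\Gamma(s_k)\Gamma(2s_k+a)} .
\end{equation*}
On the other hand, \eqref{cl} gives $\ln F_n(a[1])=\frac{a^2-a}{2\kappa}\ln N+T_\re(a[0])+o(1)$. This proves \eqref{Te0}.

Now write \eqref{DF}, \eqref{Qh} and \eqref{master} for $w$ and for $(1-x)^{\beta_+}(1+x)^{\beta_-}$, and subtract. The terms involving only the two edges cancel, and \eqref{DF} gives the term linear in $n$. Put $z_0=1$ and $z_{m+1}=-1$. All the $z_j$ lie on the unit circle, so
\begin{equation*}
|(1-z_jz_k)(1-z_j\bar z_k)|=2|t_j-t_k|,\qquad2\Re\sum_{k\ge1}V_kz_j^k=\ln h(t_j)-V_0 .
\end{equation*}
The linear term of $Q$ equals the interaction with two charges $-\frac12$ at $\pm1$. It therefore turns $a_+$ and $a_-$ into $\alpha_0$ and $\alpha_{m+1}$. This accounts for the last three sums in the theorem.

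Finally, for $1\le j\le m$, the diagonal term of the double integral in $Q(\hat\mu_0)$, minus $Q_\rb(\alpha_j[1])$, is
\begin{equation*}
\frac{\alpha_j^2}{4\kappa}\ln\frac N{|1-z_j^2|}+o(1)=\frac{\alpha_j^2}{4\kappa}\ln\frac n{\sqrt{1-t_j^2}}+o(1).
\end{equation*}
Adding $T_\rb(\alpha_j[0])$ gives the remaining sum. \qed

\subsection{Proof of Theorem \ref{thm3}}

It suffices to prove \eqref{unif} along sequences with $t\to t^*\in[1,d]$. Put $z=1/\varphi(t)=e^{-u/N}$, so that
\begin{equation*}
\mu_0=a[1]+a[-1]+\alpha[z]+\alpha[-z].
\end{equation*}
At both edges take the configuration $\bu=a[0]+\alpha[u]$. It is admissible because $\beta>-1$ and $\alpha+\beta>-1$. Formula \eqref{master} holds with this choice even if $t^*>1$. In that case $u\to\infty$, so the points $\pm z$ belong to $\nu$ in Proposition \ref{prop-cl} and are discarded in Lemma \ref{lem-split}, and the proof is unchanged.

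Up to $o(1)$ and terms independent of $t$, direct substitution gives
\begin{equation*}
Q(\hat\mu_0)-2Q_\re(\bu+1)=-\frac{\alpha(\alpha+2a-1)}\kappa\ln\frac{1-z^2}{2\ln(1/z)}-\frac{\alpha^2}\kappa\ln\frac{1+z^2}2 .
\end{equation*}
The right-hand side tends to $0$ as $z\to1$. The part of the series in \eqref{Qh} that depends on $t$ is $-\frac{2\alpha}\kappa\sum_{k\ge1}V_{2k}z^{2k}$, and the corresponding part of the first term in \eqref{DF} is $\alpha u$. Subtracting the same formulas for $t=1$ gives \eqref{unif}.

Lemma \ref{lem-split}, applied to convergent sequences $u$, shows that $\mathcal E$ is continuous. For $u\to\infty$ it gives $R_\re(a[0]+\alpha[u])\to R_\re(a[0])$. Since
\begin{equation*}
Q_\re(a[1]+\alpha[u+1])-Q_\re(a[1])=-\frac{a\alpha}\kappa\ln(u+2)+\frac{\alpha-\alpha^2}{2\kappa}\ln(2u+2),
\end{equation*}
this proves \eqref{conn}. \qed

\end{document}
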